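\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Kp}{\ensuremath{(\mathrm{K}_p)}}
\newcommand{\BPh}{\widehat{BP}}

\title{Abelian Crossed Products and the Chow Ring of $B\PGL_n$}
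\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use abelian crossed products to study the classifying space of central simple
algebras of degree $n$. Suppose $n$ is divisible by the cube of a prime $p$. We show
that $B\PGL_n$ is not mixed Tate over $\C$, and that over a suitable extension field its
Chow ring is not finitely generated: a single Chow group modulo $p$ can be made as large
as one likes. The same holds for algebras of degree $n$ and exponent dividing $m$ whenever
$p^3\mid m\mid n$. The proof also shows that $BPU(n)$ has Morava $K$-theory in odd
degrees. Thus the evenness conjecture of Kono and Yagita fails for a connected simple
Lie group at every prime, including $2$. The obstruction is an unramified Brauer class on the
center of a generic abelian crossed product, which we carry to $B\PGL_n$ by means of
an Euler class.
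\end{abstract}

\section{Introduction}

An Azumaya algebra of degree $n$ is the same thing as a torsor under $\PGL_n$. The
\emph{Chow ring} $\CH^*(B\PGL_n)$ is the ring of all characteristic classes of such
algebras with values in Chow groups \cite{To99}. It can be computed on the
variety $U_r$ of $r$-tuples generating $M_n(\C)$, taken up to conjugation, for $r$ large.
The function field of $U_r$ is the center of the generic division algebra of
degree $n$, and whether this field is stably rational is one of the oldest questions
about division algebras.

For many groups $G$ the classifying space is much more than stably rational. It is
\emph{mixed Tate} in the sense of Totaro \cite{To16}, which means roughly that its motive is
built from affine spaces. This property forces all unramified cohomology of positive degree to vanish
and makes the Chow ring independent of the ground field. It is natural to hope that
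$B\PGL_n$ is mixed Tate, since this would explain at one stroke why no obstruction
to the rationality of the center has been found. In this paper we prove that
$B\PGL_n$ is not mixed Tate if $p^3\mid n$ for some prime $p$
(Theorem \ref{main}/\ref{main2}). The first case is $n=8$.

The failure has two further consequences. First, there is an integer $j$ such that
$\CH^j((B\PGL_n)_F)/p$ has arbitrarily large infinite dimension for suitable fields
$F\supset\C$. So the characteristic classes of Azumaya algebras of degree $n$ need not
form a finitely generated ring. For large $r$ the variety $U_r$ cannot be cut into
products of affine spaces and tori (Corollary \ref{generic}).

Second, the failure is visible in topology. Kono and Yagita \cite{KY} conjectured that
the Morava $K$-theories of the classifying space of a compact Lie group are
concentrated in even degrees. We show that $K(h)^{\mathrm{odd}}(BPU(n))\neq0$ at the prime
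$p$ for all large $h$.

We do not decide whether the center of the generic division algebra is stably
rational. What we disprove is the stronger property; see Remark \ref{rationality}.

\subsection{Classifying spaces and related definitions}\label{defs}
Varieties and groups are over $\C$ unless another field is named. Reductive groups
need not be connected. Cohomology is singular cohomology, with coefficients in $\Fp$
unless others are shown.

Let $G$ be reductive. An \emph{approximation} to $BG$ is a smooth quasi-projective
variety $U=V^\circ/G$, where $V$ is a representation of $G$, the subset $V^\circ\subset V$
is open and $G$-stable with complement of codimension at least $2$, and $V^\circ\to U$ is a
$G$-torsor. The codimension can be made as large as desired. For a smooth variety $W$, the groups
$\CH^i(BG\times W)$ and $H^i(BG\times W)$ agree with those of $U\times W$ once the
codimension is large compared with $i$. For every approximation, homotopy invariance
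and localization show that
\begin{equation}\label{onto}
\CH^*(BG\times W)\longrightarrow \CH^*(U\times W)\quad\text{is surjective.}
\end{equation}
The same holds over any extension field of $\C$. See \cite{To99} and \cite{EG}. If $BG$ is mixed Tate, then the exterior product
$\CH^*(BG)\otimes\CH^*(W)\to\CH^*(BG\times W)$ is an isomorphism for every smooth $W$
\cite[\S\S7--8]{To16}. This is the only fact about mixed Tate motives that we use.

A Brauer class over a function field $K/\C$ is \emph{unramified} if its residue vanishes at
every discrete valuation of $K/\C$. These classes form a group $\Br_\nr(K)$, which equals
$\Br(W)$ for any smooth projective model $W$ of $K$. The group $\Br_\nr(\C(U))$ does not
depend on the approximation $U$, and we write it as $\Br_\nr(BG)$. See \cite{CTS}.

An \emph{abelian crossed product} is a central simple algebra with a maximal subfield
that is Galois over the center with abelian group.

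\subsection{Related results}
The center of the generic division algebra is rational for $n\leq4$, and for $n=5$ by
Belmans \cite{Be}. It is stably rational when $n\mid420$; see \cite[\S4.2]{BPT} for the present
state of the problem. Saltman showed that its unramified cohomology vanishes in degrees $2$ and $3$ for all
$n$ \cite{Sa85,Sa97}. The Chow ring of $B\PGL_n$ over $\C$ was described by Vezzosi \cite{Ve} for
$n=3$ and by Vistoli \cite{Vi} for $n$ an odd prime.

The closest earlier work is Totaro's \cite{To16}. He proved that a finite group with
nontrivial unramified cohomology has a classifying space that is not mixed Tate, and that its Chow groups can
be infinitely generated over large fields. His argument cannot be applied to $\PGL_n$ as it stands,
because no unramified class for $\PGL_n$ is known. On the topological side, Kriz
\cite{Kr} and Kriz and Lee \cite{KL} found finite $p$-groups, for odd $p$, whose classifying
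spaces have odd Morava $K$-theory. We know of no earlier example that is connected, or
that is at the prime $2$.

Generic abelian crossed products go back to Amitsur and Saltman \cite{AS}. McKinnie
\cite{Mc} constructs such algebras from the relation module of an elementary abelian group and its canonical
cocycle, and compares their structure with torsion in the Chow groups of their
Severi--Brauer varieties. Our starting point is an algebra of the same kind, for a group
of rank at least $3$. That such an algebra produces an unramified Brauer class is an
observation of Saltman \cite{Sa87}; see also \cite[\S8]{CTS}. Section \ref{example} adapts it to our groups.

The point of this paper is that the group classifying these crossed products is the
centralizer of an elementary abelian subgroup of $\PGL_n$, and that a suitable K\"unneth
property passes from a group to all such centralizers. The latter step combines
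Quillen's use of a flag bundle \cite{Qu} with Duflot's argument for regular elements
\cite{Du}. It is in the spirit of Lannes's $T$-functor, which Hemminger \cite{He} has
computed for equivariant Chow rings. We give a direct proof that treats Chow groups and
cobordism together.

\subsection{Outline of paper}
In section \ref{example} we construct the algebra $\Delta$, state the main theorem, and show
that a tensor power of $\Delta$ is unramified and not split. In section \ref{kunneth} we introduce
a K\"unneth condition \Kp\ and show that an unramified Brauer class violates it. In section
\ref{centralizers} we prove that \Kp\ is inherited by centralizers of elementary abelian $p$-subgroups.
Section \ref{final} contains the proof of the main theorem.

\section{The example}\label{example}

Fix a prime $p$ and integers $m,n$ with $p^3\mid m\mid n$. In this section
\[G=\SL_n/\mu_m .\]
A $G$-torsor determines an algebra of degree $n$ and exponent dividing $m$. For $m=n$ we have $G=\PGL_n$.

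Write $n=p^sd$ with $p\nmid d$, so that $s\geq3$. Let $\Gamma=(\Z/p\Z)^s$, and choose a
decomposition
\[\C^n=\bigoplus_{\gamma\in\Gamma}E_\gamma,\qquad\dim E_\gamma=d.\]
Let $H=\Hom(\Gamma,\C^*)$, and let $h\in H$ act on $E_\gamma$ by the scalar $h(\gamma)$.
The elements of $\Gamma$ sum to zero, so $h$ has determinant $1$. Since $h(0)=1$, only the identity of $H$
acts as a scalar on $\C^n$. Thus $H$ is a subgroup of $G$.

Let $\widetilde Z\subset\SL_n$ consist of those $g$ for which there is a $\tau\in\Gamma$ with
$gE_\gamma=E_{\gamma+\tau}$ for all $\gamma$. The map $g\mapsto\tau$ is onto $\Gamma$,
and its kernel is the connected group
\[\widetilde Z^0=\Big\{(g_\gamma)\in\prod_{\gamma}\GL(E_\gamma)\ :\ \prod_\gamma\det g_\gamma=1\Big\}.\]
This kernel contains $\mu_m$. Put $Z=\widetilde Z/\mu_m$ and $Z^0=\widetilde Z^0/\mu_m$.

\begin{lemma}\label{centralizer}
$Z$ is the centralizer of $H$ in $G$.
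\end{lemma}
\begin{proof}
The image of $g\in\SL_n$ centralizes $H$ if and only if $hgh^{-1}=\lambda(h)g$ for a function
$\lambda:H\to\mu_m$. Such a $\lambda$ is a character, so $\lambda(h)=h(\tau)$ for some
$\tau\in\Gamma$. Conversely, every character of $H$ takes values in $\mu_p\subset\mu_m$.
The identity $hg=h(\tau)gh$ holds for all $h$ exactly when $gE_\gamma=E_{\gamma+\tau}$ for all $\gamma$.
\end{proof}

Let $U=V^\circ/Z$ be an approximation to $BZ$, and put $K=\C(U)$. Twisting $M_n(\C)$ by the
torsor $V^\circ\to U$ gives an Azumaya algebra $\mathcal A$ on $U$. Let $\Delta$ be its
generic fiber, a central simple $K$-algebra of degree $n$.

The field $L=\C(V^\circ/Z^0)$ is Galois over $K$ with group $\Gamma$. It embeds in $\Delta$
as the twist of the algebra of matrices that are scalar on each $E_\gamma$. Hence $\Delta$ is an
abelian crossed product when $d=1$. In general, over $L$ the torsor reduces to $Z^0$, which fixes the
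projection onto $E_0$. So $\Delta\otimes_KL$ has an idempotent of reduced rank $d$, and
\begin{equation}\label{dkills}
d\,[\Delta\otimes_KL]=0\quad\text{in }\Br(L).
\end{equation}

Here is our main result. We prove it in section \ref{final}. We write $\BPh$ for the $p$-completion of the
Brown--Peterson spectrum and $K(h)$ for Morava $K$-theory of height $h$ at $p$.

\begin{theorem}\label{main}
Let $p$ be a prime, let $p^3\mid m\mid n$, and let $G=\SL_n/\mu_m$.
\begin{enumerate}
\item[(a)] There is a smooth projective complex variety $W$ for which
\[\CH^*(BG)\otimes\CH^*(W)\longrightarrow\CH^*(BG\times W)/p\]
is not surjective. In particular, $BG$ is not mixed Tate.
\item[(b)] There is an integer $j$ with the following property. For every cardinal $\kappa$ there is a
field $F\supset\C$ with $\dim_{\Fp}\CH^j(BG_F)/p\geq\kappa$. For infinite $\kappa$, the ring
$\CH^*(BG_F)$ is not finitely generated.
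\item[(c)] $\BPh{}^*(BG)$ is not Landweber flat, and $K(h)^{\mathrm{odd}}(BG)\neq0$ for all
sufficiently large $h$.
\end{enumerate}
\end{theorem}

\begin{remark}
A graded $BP^*$-module is \emph{Landweber flat} if $p,v_1,v_2,\ldots$ is a regular
sequence on it. The space $BG$ is homotopy equivalent to $B(SU(n)/\mu_m)$. So for $m=n$, part (c)
is a statement about $BPU(n)$.
\end{remark}

\subsection{Exponent and ramification}
For $d=1$ and $m=n$, the next lemma corresponds to the fact, used in \cite{Mc}, that the canonical
cocycle of $\Gamma$ has order $|\Gamma|$.

\begin{lemma}\label{exponent}
$\Delta$ has exponent $m$.
\end{lemma}
\begin{proof}
Since $(\C^n)^{\otimes m}$ is a representation of $G$, the algebra $\Delta^{\otimes m}$ is split.

Suppose $\Delta^{\otimes k}$ is split. As $U$ is smooth, $\Br(U)$ injects into $\Br(K)$. Hence
$\mathcal A^{\otimes k}\cong\End(\mathcal E)$ for a vector bundle $\mathcal E$ on $U$. The pullback of
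$\mathcal A^{\otimes k}$ to $V^\circ$ has two $\widetilde Z$-equivariant modules of rank $n^k$.
One is the pullback of $\mathcal E$, on which $\mu_m$ acts trivially. The other is
$(\C^n)^{\otimes k}\otimes\mathcal O$, on which $\zeta\in\mu_m$ acts by $\zeta^k$. The module
homomorphisms from the first to the second form a $\widetilde Z$-equivariant line bundle on $V^\circ$,
on which $\zeta$ acts by $\zeta^k$. Line bundles on $V^\circ$ are trivial and units on $V^\circ$ are
constant. So this bundle is given by a character $\psi$ of $\widetilde Z$ with
$\psi(\zeta)=\zeta^k$.

The determinants of the blocks identify the character group of $\widetilde Z^0$ with
$\Z[\Gamma]/\Z\nu$, where $\nu$ is the sum of the group elements. The restriction of $\psi$ to $\widetilde Z^0$ is
$\Gamma$-invariant. If $x\in\Z[\Gamma]$ represents it, then $\gamma x-x=c_\gamma\nu$ for integers
$c_\gamma$. Taking augmentations gives $c_\gamma=0$, so $x\in\Z\nu$. Thus $\psi$ is trivial on
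$\widetilde Z^0$, and in particular on $\mu_m$. Therefore $m\mid k$.
\end{proof}

\begin{lemma}\label{unramified}
The class $(m/p)[\Delta]$ is unramified.
\end{lemma}
\begin{proof}
Let $v$ be a discrete valuation of $K/\C$ and let $w$ be an extension of $v$ to $L$. Denote the residue fields by
$k(v)$ and $k(w)$, and let $\chi\in H^1(k(v),\Q/\Z)$ be the residue of $[\Delta]$ at $v$.
Since the residue characteristic is zero, the inertia group is a cyclic subgroup of $\Gamma$. So the
ramification index $e$ divides $p$. The residue of $[\Delta\otimes_KL]$ at $w$ is $e\chi_{k(w)}$.
By \eqref{dkills}, the character $pd\chi$ becomes trivial over $k(w)$.

The extension $k(w)/k(v)$ is Galois and its group is a subquotient of $\Gamma$. Hence every character
that it splits is killed by $p$. This gives $p^2d\chi=0$. Also $m\chi=0$ by Lemma \ref{exponent}.
Since $p\nmid d$ and $p^3\mid m$, the integer $\gcd(p^2d,m)$ divides $m/p$. So $(m/p)\chi=0$.
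\end{proof}

\begin{corollary}\label{saltman}
$\Br_\nr(BZ)$ contains an element of order $p$.
\end{corollary}
\begin{proof}
The class $(m/p)[\Delta]$ has order $p$ by Lemma \ref{exponent} and is unramified by Lemma \ref{unramified}.
\end{proof}

\section{A K\"unneth condition}\label{kunneth}

Our spaces have the homotopy type of CW complexes. For a space $B$, let $\T^*(B)\subset H^*(B)$ be
the set of classes $x$ with the following property: for every finite complex $C$ and every map
$f:C\to B$, the class $f^*x$ is in the image of the Thom map $MU^*(C)\to H^*(C)$.

This is a graded subring of $H^*(B)$. It is preserved by pullback and contains the Chern
classes of complex vector bundles. On a smooth variety it contains the class of every subvariety, since that class is the image
of the cobordism class of a resolution of singularities (compare \cite{To97}). A map from a finite complex to
$BG\times W$ factors up to homotopy through $U\times W$, for an approximation $U$ of large codimension. Therefore
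\begin{equation}\label{algebraic}
\cl\big(\CH^*(BG\times W)\big)\subset\T^*(BG\times W)
\end{equation}
for every reductive group $G$ and smooth variety $W$, where $\cl$ is the cycle class map modulo $p$.

\begin{lemma}\label{flag}
Let $\pi:B'\to B$ be an iterated projective bundle of complex vector bundles, and let $x\in H^*(B)$.
If $\pi^*x\in\T^*(B')$, then $x\in\T^*(B)$.
\end{lemma}
\begin{proof}
Let $C\to B$ be a map from a finite complex, and let $C'$ be the pullback of $B'$ to $C$. Then $C'$ has the
homotopy type of a finite complex. The module $MU^*(C')$ is free over $MU^*(C)$ on certain monomials
in the first Chern classes of the tautological line bundles, and one of these monomials is $1$. Their images are a basis of
$H^*(C')$ over $H^*(C)$. Lift $\pi^*x|_{C'}$ to $MU^*(C')$. The coefficient of $1$ in this lift maps
to $x|_C$.
\end{proof}

For an elementary abelian $p$-group $H$, let $P_H\subset H^*(BH)$ be the subring generated by the first Chern
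classes $y_\chi$ of the characters $\chi$ of $H$. It is a polynomial ring, $H^*(BH)$ is a free
$P_H$-module, and $y_\chi\neq0$ for $\chi\neq1$. All of this holds for $p=2$ as well.

\begin{lemma}\label{landweber}
For every space $B$ we have $\T^*(BH\times B)\subset P_H\otimes\T^*(B)$.
\end{lemma}
\begin{proof}
By induction on the rank we may assume $H=\mu_p$. Let $S_k=S^{2k+1}/\mu_p$. This is the circle bundle of the
$p$-th power of the tautological line bundle on $\C P^k$. Let $y$ be the first Chern class of the tautological
bundle, in cobordism or in cohomology, and let $[p](y)$ be the $p$-series of the formal group law of $MU$. For an
$MU^*$-module $Q$ put
\[N_k(Q)=\ker\big([p](y):Q[y]/(y^{k+1})\to Q[y]/(y^{k+1})\big).\]
For a finite complex $C$, the Gysin sequence gives exact sequences
\begin{equation}\label{gysin}
MU^*(C)[y]/(y^{k+1})\longrightarrow MU^*(S_k\times C)\longrightarrow N_k(MU^*(C)),
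\end{equation}
compatible with restriction from $k'$ to $k$ for $k'\geq k$.

We claim that the inverse system $N_k(MU^*(C))$ is pro-zero. That is, for each $k$ the map
$N_{k'}\to N_k$ vanishes for some $k'\geq k$. The functors $N_k$ are left exact, so the modules $Q$ for which
$N_k(Q)$ is pro-zero are closed under extensions. By Landweber's filtration theorem
\cite{La73,La76}, $MU^*(C)$ has a finite filtration whose quotients are shifts of rings $R=MU^*/\mathfrak p$.
Here $\mathfrak p$ is zero or one of the invariant prime ideals $(q,v_1,\ldots,v_{h-1})$, with $q$ a prime
and $1\leq h<\infty$. Each such $R$ is a domain in which $[p](y)\neq0$: the leading term is $py$ if
$p\notin\mathfrak p$, and it is $v_hy^{p^h}$ if $q=p$. If the leading term has degree $a$ in $y$, then
every element of $N_{k+a}(R)$ is divisible by $y^{k+1}$. So $N_{k+a}(R)\to N_k(R)$ is zero, and the claim follows.

Now let $z\in\T^i(B\mu_p\times B)$. Let $x$ generate $H^1(B\mu_p)$ and write
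\[z=\sum_l y^l\otimes a_l+\sum_l xy^l\otimes b_l,\qquad a_l,b_l\in H^*(B).\]
Fix a map $C\to B$ from a finite complex. Take $k\geq i$, and take $k'$ as in the claim. Lift
$z$ to $MU^*(S_{k'}\times C)$ and restrict the lift to $S_k\times C$. By \eqref{gysin}, this restriction is a
polynomial in $y$ with coefficients in $MU^*(C)$. The classes $y^l$ and $xy^l$ with $0\leq l\leq k$ form a basis
of $H^*(S_k)$. Comparing coefficients shows that $b_l|_C=0$ and that $a_l|_C$ lifts to $MU^*(C)$.
Since $C$ is arbitrary, $a_l\in\T^*(B)$. Also $b_l=0$, because a class with field coefficients is determined by its
values on homology classes, and these are carried by finite complexes.
\end{proof}

Let a reductive group $G$ act on a smooth variety $X$. We write $X_G$ for the Borel construction and
$\CH^*_G(X)$ for the equivariant Chow ring \cite{EG}. For a smooth projective variety $W$ with trivial
action there is a cycle class map
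\[\cl:\CH^*_G(X\times W)\longrightarrow H^*(X_G\times W)=H^*(X_G)\otimes H^*(W).\]

\begin{definition}
The pair $(G,X)$ \emph{satisfies} \Kp\ if, for every smooth projective $W$, the image of this map lies in
$\T^*(X_G)\otimes H^*(W)$. When $X$ is a point we say that $G$ satisfies \Kp.
\end{definition}

The next proof uses the diagonal as a correspondence, as Totaro does in \cite{To16}.

\begin{proposition}\label{brauer}
Let $Z$ be a reductive group such that $\Br_\nr(BZ)$ has an element of order $p$. Then $Z$ does not satisfy \Kp.
\end{proposition}
\begin{proof}
Let $U$ be an approximation to $BZ$ with $H^2(U,\Z)=H^2(BZ,\Z)$, and let $W$ be a smooth projective variety
containing $U$ as a dense open subset. Let $\beta\in\Br(W)$ have order $p$. Identify $\mu_p$ with $\Fp$. By the Kummer sequence and the
comparison of \'etale with singular cohomology, $\beta$ is the image of a class $\xi\in H^2(W)$.

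We first show that $\xi|_U\notin\T^2(U)$. The variety $U$ has the homotopy type of a finite complex, so each element of
$\T^2(U)$ is the reduction of an integral class. Now $H^2(BZ,\Z)=\Hom(Z,\C^*)$, so every integral class of degree $2$ on $U$ is the
first Chern class of an algebraic line bundle. Its reduction therefore maps to zero in $\Br(U)$. But
$\beta|_U\neq0$, because $\Br(W)$ injects into $\Br(\C(W))$.

The graph $\Xi$ of the inclusion $U\to W$ is closed in $U\times W$. By \eqref{onto}, its class is the restriction
of some $\delta\in\CH^*(BZ\times W)$. Suppose \Kp\ holds, and write $\cl(\delta)=\sum_ix_i\otimes w_i$ with
$x_i\in\T^*(BZ)$ and $w_i\in H^*(W)$. The projection $\mathrm{pr}_1:U\times W\to U$ is proper, and
\[\xi|_U=\mathrm{pr}_{1*}\big(\cl(\Xi)\cup\mathrm{pr}_2^*\xi\big)
=\sum_i\big\langle w_i\cup\xi,[W]\big\rangle\,x_i|_U .\]
The right side lies in $\T^*(U)$, which is a contradiction.
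\end{proof}

\section{Centralizers}\label{centralizers}

In this section $G$ is any reductive group, $H\subset G$ is an elementary abelian $p$-subgroup, and $Z$ is the
centralizer of $H$ in $G$. We show that \Kp\ passes from $G$ to $Z$. To do so we replace $BG$ by a flag bundle over it, which
contains a flag bundle over $BZ$ as a closed substack.

Choose an embedding $G\subset\GL_N$ such that $H$ lies in the diagonal torus $D$. Let
$\C^N=\bigoplus_\chi V_\chi$ be the decomposition into $H$-eigenspaces, and let $M=\prod_\chi\GL(V_\chi)$ be the
centralizer of $H$ in $\GL_N$. Then $D\subset M$ and $M\cap G=Z$. Put
\[Y=\GL_N/G,\qquad Y'=M/Z\subset Y,\]
and let $D$ act on both by left translation. Note that $H$ acts trivially on $Y'$.

\begin{lemma}\label{fixed}
$Y'$ is a smooth closed subvariety of $Y$. Its normal bundle is a $D$-equivariant direct sum
$\mathcal N=\bigoplus_{\chi\neq1}\mathcal N_\chi$, where $H$ acts on $\mathcal N_\chi$ through the character $\chi$.
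\end{lemma}
\begin{proof}
The fixed locus $Y^H$ is smooth and closed, and its tangent space at a point $u$ is $(T_uY)^H$. For $u\in Y^H$, the orbit map
$\GL_N\to Y$, $g\mapsto gu$, is $H$-equivariant when $H$ acts on $\GL_N$ by conjugation. Its differential at $1$ is
surjective. Taking $H$-invariants is exact, so $\mathrm{Lie}(M)\to(T_uY)^H$ is surjective. Thus every $M$-orbit in
$Y^H$ is open in $Y^H$, and hence every such orbit is also closed. In particular this holds for $Y'$.
It follows that $T_uY'=(T_uY)^H$ for $u\in Y'$, so $H$ has no nonzero invariants in the fibers of $\mathcal N$. The $H$-eigenbundles are
$D$-stable because $D$ is commutative.
\end{proof}

Let $e\in\CH^*_D(Y')$ be the top Chern class of $\mathcal N$. We use the same letter for its class in $H^*(Y'_D)$.

\begin{lemma}\label{euler}
If $x\in H^*(Y'_D)$ and $ex\in\T^*(Y'_D)$, then $x\in\T^*(Y'_D)$.
\end{lemma}
\begin{proof}
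Multiplication $H\times D\to D$ is a homomorphism, and $H$ acts trivially on $Y'$. So there is an induced map
\[\mu:BH\times Y'_D\longrightarrow Y'_D,\]
whose restriction to $\{\mathrm{pt}\}\times Y'_D$ is homotopic to the identity. The bundle $\mu^*\mathcal N_\chi$ is the exterior
tensor product of $\mathcal N_\chi$ with the line bundle on $BH$ defined by $\chi$. If $r_\chi$ is the rank of $\mathcal N_\chi$, then
\[\mu^*e=\prod_{\chi\neq1}\ \sum_{i=0}^{r_\chi}y_\chi^{\,r_\chi-i}\otimes c_i(\mathcal N_\chi).\]
This element belongs to $P_H\otimes\T^*(Y'_D)$. Its component of highest degree in the first factor is
$e_H\otimes1$, where $e_H=\prod_\chi y_\chi^{r_\chi}$. Since $e_H$ is a nonzero element of $P_H$, it is not a zero divisor in $H^*(BH)$.

Let $Q=H^*(Y'_D)/\T^*(Y'_D)$, which is a module over $\T^*(Y'_D)$. Multiplication by $\mu^*e$ is injective on
$H^*(BH)\otimes Q$. Indeed, if a nonzero element has $z$ as its component of highest degree in the first factor, then
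its product with $\mu^*e$ has highest component $(e_H\otimes1)z\neq0$.

Now suppose $ex\in\T^*(Y'_D)$. By Lemma \ref{landweber},
\[\mu^*e\cdot\mu^*x\in\T^*(BH\times Y'_D)\subset P_H\otimes\T^*(Y'_D).\]
So the image of $\mu^*x$ in $H^*(BH)\otimes Q$ is killed by $\mu^*e$, and is therefore zero. Its component in
$H^0(BH)\otimes Q$ is the image of $x$ in $Q$.
\end{proof}

\begin{proposition}\label{inherit}
If $G$ satisfies \Kp, then so does $Z$.
\end{proposition}
\begin{proof}
The group $D\times G$ acts on $\GL_N$ by left and right translation, and each factor acts freely. Hence, for any smooth projective $W$,
\[Y_D\simeq(D\backslash\GL_N)_G,\qquad\CH^*_D(Y\times W)=\CH^*_G\big((D\backslash\GL_N)\times W\big).\]
The variety $D\backslash\GL_N$ is a $G$-equivariant affine space bundle over the variety of complete flags in $\C^N$.
By homotopy invariance and the projective bundle theorem, $\CH^*_D(Y\times W)$ is generated as a module over
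$\CH^*(BG\times W)$ by monomials in the first Chern classes of characters of $D$. The cohomology classes of these
monomials lie in $\T^*(Y_D)$. Since $G$ satisfies \Kp, so does the pair $(D,Y)$.

In the same way, $Y'_D\simeq(D\backslash M)_Z$, and there is a projection $\pi:Y'_D\to BZ$ that also induces a pullback on Chow rings.
Each $V_\chi$ is a representation of $Z$. Up to homotopy, $\pi$ is the fiber product of the complete flag bundles of these representations.
So Lemma \ref{flag} applies to $\pi$.

Let $\delta\in\CH^*(BZ\times W)$. Write $\cl(\delta)=\sum_lx_l\otimes w_l$, where the $w_l$ are a homogeneous basis of $H^*(W)$.
We must show that each $x_l$ is in $\T^*(BZ)$. Let $\delta'\in\CH^*_D(Y'\times W)$ be the pullback of $\delta$, and let
$\iota:Y'\times W\to Y\times W$ be the inclusion, which is closed by Lemma \ref{fixed}. Since $(D,Y)$ satisfies \Kp,
\[\cl(\iota_*\delta')\in\T^*(Y_D)\otimes H^*(W).\]
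Restrict this class to $Y'_D\times W$. The self-intersection formula $\iota^*\iota_*\delta'=e\,\delta'$ gives
\[\sum_l(e\cdot\pi^*x_l)\otimes w_l\in\T^*(Y'_D)\otimes H^*(W).\]
Thus $e\cdot\pi^*x_l\in\T^*(Y'_D)$ for each $l$. By Lemma \ref{euler} we have $\pi^*x_l\in\T^*(Y'_D)$, and by Lemma \ref{flag} we have
$x_l\in\T^*(BZ)$.
\end{proof}

\section{$B\PGL_n$ is not mixed Tate}\label{final}

It remains to turn the failure of \Kp\ into the three assertions of the theorem. In the next three lemmas
$G$ is any reductive group that does not satisfy \Kp. We fix a smooth projective $W$ and a homogeneous class
$\delta\in\CH^*(BG\times W)$ with
\begin{equation}\label{bad}
\cl(\delta)\notin\T^*(BG)\otimes H^*(W).
\end{equation}

\begin{lemma}\label{parta}
Modulo $p$, the class $\delta$ is not in the image of $\CH^*(BG)\otimes\CH^*(W)$.
\end{lemma}
\begin{proof}
If $\delta\equiv\sum_ia_i\times b_i$ modulo $p$, then $\cl(\delta)=\sum_i\cl(a_i)\otimes\cl(b_i)$. Each $\cl(a_i)$ lies in
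$\T^*(BG)$ by \eqref{algebraic}. This contradicts \eqref{bad}.
\end{proof}

The passage from Lemma \ref{parta} to large Chow groups follows \cite{To16}. We include the argument.

\begin{lemma}\label{partb}
There is an integer $j$ such that, for every set $I$, there is a field $F\supset\C$ with
$\dim_{\Fp}\CH^j(BG_F)/p\geq|I|$.
\end{lemma}
\begin{proof}
Suppose first that $\CH^*(BG)/p\to\CH^*(BG_E)/p$ is surjective for every finitely generated field $E/\C$. Let $U$ be an
approximation to $BG$. By \eqref{onto}, the map $\CH^*(U)/p\to\CH^*(U_E)/p$ is surjective too. For an integral variety $X$ there is an exact sequence
\[\bigoplus_{X'\subsetneq X}\CH_*(U\times X')\longrightarrow\CH_*(U\times X)\longrightarrow\CH_*(U_{\C(X)})\longrightarrow0,\]
where $X'$ runs over the integral closed subvarieties other than $X$. Induction on $\dim X$ shows that
$\CH_*(U)\otimes\CH_*(X)\to\CH_*(U\times X)/p$ is surjective. Take $X=W$, and take $U$ to be an approximation whose codimension is
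large compared with the degree of $\delta$. This contradicts Lemma \ref{parta}.

So there are a smooth integral variety $X$, an integer $j$, and a class $z\in\CH^j(BG_{\C(X)})/p$ that is not
\emph{constant}, meaning that it does not come from $\CH^j(BG)/p$. Extend $z$ to a class $\tilde z\in\CH^j(BG\times X)/p$.
Let $F$ be the union of the fields $\C(X^J)$ as $J$ runs over the finite subsets of $I$. For $i\in I$, let
$z_i\in\CH^j(BG_F)/p$ be the pullback of $z$ along the $i$-th projection.

Suppose that $\sum_i\lambda_iz_i=0$, a finite sum with $\lambda_i\in\Fp$. Chow groups commute with directed unions of fields. So the relation
$\sum_i\lambda_i\mathrm{pr}_i^*\tilde z=0$ holds on $BG\times\Omega$, for some finite $J$ and some dense open $\Omega\subset X^J$.
Choose a complex point of $\Omega$ and an index $i\in J$. Restrict the relation to the copy of $X$ through this point along which only the
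$i$-th coordinate varies. This copy meets $\Omega$ in a dense open set, and on it every term other than the $i$-th is constant.
Hence $\lambda_iz$ is constant, and so $\lambda_i=0$. The $z_i$ are therefore linearly independent.
\end{proof}

For the topological statement we use two results of Ravenel, Wilson and Yagita \cite[\S1]{RWY} about a space $B$ of finite type.
First, if $K(h)^*(B)$ is concentrated in even degrees for infinitely many $h$, then it is so for all $h\geq1$. Second, in that case
$\BPh{}^*(B)$ is Landweber flat.

\begin{lemma}\label{partc}
$\BPh{}^*(BG)$ is not Landweber flat, and $K(h)^{\mathrm{odd}}(BG)\neq0$ for all sufficiently large $h$.
\end{lemma}
\begin{proof}
By the results just quoted it is enough to prove the first assertion.

For a finite complex $C$, the groups $MU^i(C)$, $BP^i(C)$ and $\BPh{}^i(C)=BP^i(C)\otimes\Z_p$ have the same image in $H^i(C)$.
It follows that, for a space $B$ of finite type, $\T^i(B)$ is the image of $\BPh{}^i(B)$. One inclusion is clear. For the other, let $x\in\T^i(B)$.
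The lifts of $x$ over each skeleton form a nonempty closed subset of a finitely generated $\Z_p$-module. By compactness there is a compatible system of
lifts, and by Milnor's exact sequence this system comes from a class on $B$. In particular, by \eqref{algebraic},
$\cl(\delta)$ lifts to $\BPh{}^*(BG\times W)$.

Suppose that $\BPh{}^*(BG)$ is Landweber flat. By the exact functor theorem \cite{La76}, the functor
$C\mapsto\BPh{}^*(BG)\otimes_{BP^*}BP^*(C)$ is a cohomology theory on finite complexes. The exterior product
\[\BPh{}^*(BG)\otimes_{BP^*}BP^*(C)\longrightarrow\BPh{}^*(BG\times C)\]
is then a map of cohomology theories. It is an isomorphism when $C$ is a point, and hence for every finite $C$. Take $C=W$. The lift of
$\cl(\delta)$ is a finite sum of exterior products, so $\cl(\delta)\in\T^*(BG)\otimes H^*(W)$. This contradicts \eqref{bad}.
\end{proof}

\begin{theorem}[Theorem \ref{main}, in a more general form]\label{main2}
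Let $G$ be a reductive group over $\C$. Suppose $G$ has an elementary abelian $p$-subgroup whose centralizer $Z$ satisfies
$\Br_\nr(BZ)[p]\neq0$. Then assertions {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem \ref{main} hold for $G$. The hypothesis is satisfied by
$G=\SL_n/\mu_m$ whenever $p^3\mid m\mid n$, and in particular by $\PGL_n$ whenever $p^3\mid n$.
\end{theorem}
\begin{proof}
The group $Z$ is reductive, being the centralizer of a finite subgroup of a reductive group. By Proposition \ref{brauer} it does not satisfy \Kp.
By Proposition \ref{inherit}, neither does $G$.

Part (a) is Lemma \ref{parta}, together with the fact about mixed Tate motives recalled in section \ref{defs}. Part (b) is Lemma \ref{partb}, since
each homogeneous part of a finitely generated graded ring with degree zero part $\Z$ is a finitely generated group. Part (c) is Lemma \ref{partc}.
The last sentence follows from Lemma \ref{centralizer} and Corollary \ref{saltman}.
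\end{proof}

\begin{corollary}\label{generic}
Let $p^3\mid n$, and let $U_r$ be the variety of $r$-tuples generating $M_n(\C)$, up to conjugation. There are an integer $j$ and a field
$F\supset\C$ such that $\CH^j((U_r)_F)/p$ is infinite for all large $r$. For large $r$, the variety $U_r$ is not a finite disjoint union of locally closed
subvarieties of the form $\mathbb A^a\times\mathbb G_m^b$.
\end{corollary}
\begin{proof}
For large $r$, the variety $U_r$ is an approximation to $B\PGL_n$, and the codimension of the complement tends to infinity with $r$.
So Theorem \ref{main}(b) gives the first assertion. Over any field, the Chow group of $\mathbb A^a\times\mathbb G_m^b$ is generated by the
fundamental class. Given a decomposition into such pieces, the localization sequence would show that $\CH_*((U_r)_F)$ is finitely generated.
\end{proof}

\begin{remark}
Theorem \ref{main2} also applies to a finite group $G$ with $\Br_\nr(BG)[p]\neq0$; take $H$ to be trivial. Parts (a) and (b) are then
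Totaro's results \cite{To16}. Part (c) says that such a group has odd Morava $K$-theory. Finite $p$-groups with
$\Br_\nr(BG)\neq0$ exist for every $p$ by \cite{Sa84}, so this gives finite examples at the prime $2$ as well.
\end{remark}

\begin{remark}\label{rationality}
The class $(m/p)[\Delta]$ is unramified only because $\Delta$ contains the field $L$. For the generic $G$-torsor, the
corresponding multiple of the Brauer class is ramified. In the proof of Proposition \ref{inherit}, the cycle $\delta$ is pushed
forward along a closed embedding of positive codimension, so the resulting obstruction is not a birational one. The stable rationality of
the center of the generic division algebra therefore remains open. Corollary \ref{generic} shows that, when $p^3\mid n$ and $r$ is large, it cannot be
proved by decomposing $U_r$ into cells and tori.
\end{remark}

\begin{remark}
The hypothesis $p^3\mid m$ is needed for Lemma \ref{unramified}, whose proof bounds the $p$-part of the order of a residue only by $p^2$. We do not know whether
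$B\PGL_{p^2}$ is mixed Tate for odd $p$. Nor do we know the answer for $\SL_{p^2}/\mu_p$ with $p$ odd, the group attached to the algebras of index $p^2$ and exponent
$p$ studied in \cite{Mc}.
\end{remark}

\begin{thebibliography}{RWY98}

\bibitem[AS78]{AS}
S.~A. Amitsur and D.~Saltman.
Generic abelian crossed products and $p$-algebras.
\emph{J. Algebra} 51 (1978), 76--87.

\bibitem[Be26]{Be}
P.~Belmans.
The generic division algebra of degree 5 has rational center.
arXiv:2612.01836.

\bibitem[BPT26]{BPT}
P.~Belmans, G.~Petrella and S.~Torres.
Brauer groups of resolved quiver moduli via gerbes.
arXiv:2607.06164.

\bibitem[CTS07]{CTS}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc.
The rationality problem for fields of invariants under linear algebraic groups (with special regards to the Brauer group).
In \emph{Algebraic groups and homogeneous spaces}, Tata Inst. Fund. Res., 2007, 113--186. arXiv:math/0507154.

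\bibitem[Du81]{Du}
J.~Duflot.
Depth and equivariant cohomology.
\emph{Comment. Math. Helv.} 56 (1981), 627--637.

\bibitem[EG98]{EG}
D.~Edidin and W.~Graham.
Equivariant intersection theory.
\emph{Invent. Math.} 131 (1998), 595--634.

\bibitem[He21]{He}
D.~Hemminger.
Lannes's $T$-functor and equivariant Chow rings.
\emph{Algebr. Geom. Topol.} 21 (2021).

\bibitem[KY93]{KY}
A.~Kono and N.~Yagita.
Brown--Peterson and ordinary and Morava $K$-theories of the classifying spaces of compact Lie groups.
\emph{Trans. Amer. Math. Soc.} 339 (1993), 781--798.

\bibitem[Kr97]{Kr}
I.~Kriz.
Morava $K$-theory of classifying spaces: some calculations.
\emph{Topology} 36 (1997), 1247--1273.

\bibitem[KL00]{KL}
I.~Kriz and K.~P. Lee.
Odd-degree elements in the Morava $K(n)$ cohomology of finite groups.
\emph{Topology Appl.} 103 (2000), 229--241.

\bibitem[La73]{La73}
P.~S. Landweber.
Associated prime ideals and Hopf algebras.
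\emph{J. Pure Appl. Algebra} 3 (1973), 43--58.

\bibitem[La76]{La76}
P.~S. Landweber.
Homological properties of comodules over $MU_*(MU)$ and $BP_*(BP)$.
\emph{Amer. J. Math.} 98 (1976), 591--610.

\bibitem[Mc08]{Mc}
K.~McKinnie.
Degeneracy and decomposability in abelian crossed products.
arXiv preprint, September 2008.

\bibitem[Qu71]{Qu}
D.~Quillen.
The spectrum of an equivariant cohomology ring I, II.
\emph{Ann. of Math.} 94 (1971), 549--602.

\bibitem[RWY98]{RWY}
D.~C. Ravenel, W.~S. Wilson and N.~Yagita.
Brown--Peterson cohomology from Morava $K$-theory.
\emph{$K$-Theory} 15 (1998), 147--199.

\bibitem[Sa84]{Sa84}
D.~J. Saltman.
Noether's problem over an algebraically closed field.
\emph{Invent. Math.} 77 (1984), 71--84.

\bibitem[Sa85]{Sa85}
D.~J. Saltman.
The Brauer group and the center of generic matrices.
\emph{J. Algebra} 97 (1985), 53--67.

\bibitem[Sa87]{Sa87}
D.~J. Saltman.
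Multiplicative field invariants.
\emph{J. Algebra} 106 (1987), 221--238.

\bibitem[Sa97]{Sa97}
D.~J. Saltman.
$H^3$ and generic matrices.
\emph{J. Algebra} 195 (1997), 387--422.

\bibitem[To97]{To97}
B.~Totaro.
Torsion algebraic cycles and complex cobordism.
\emph{J. Amer. Math. Soc.} 10 (1997), 467--493.

\bibitem[To99]{To99}
B.~Totaro.
The Chow ring of a classifying space.
In \emph{Algebraic $K$-theory}, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999, 249--281.

\bibitem[To16]{To16}
B.~Totaro.
The motive of a classifying space.
\emph{Geom. Topol.} 20 (2016), 2079--2133.

\bibitem[Ve00]{Ve}
G.~Vezzosi.
On the Chow ring of the classifying stack of $\PGL_{3,\C}$.
\emph{J. Reine Angew. Math.} 523 (2000), 1--54.

\bibitem[Vi07]{Vi}
A.~Vistoli.
On the cohomology and the Chow ring of the classifying space of $\PGL_p$.
\emph{J. Reine Angew. Math.} 610 (2007), 181--227.

\end{thebibliography}
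\end{document}
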